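\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\hhh}{\mathtt{h}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\ttt}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\udimm}{\overline{dim}_M}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\ldimh}{\underline{dim}_H}
\DeclareMathOperator{\udimp}{\overline{dim}_p}
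\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{Dimension of typical non-conformal attractors and repellers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimension of typical non-conformal and non-affine iterated function systems on $\R^d$. For a prevalent $C^r$ system, $1<r\le\infty$, the projection of a given ergodic measure has the Lyapunov dimension, and the dimension of the attractor is given by the subadditive pressure. In the supercritical case we obtain absolute continuity and positive Lebesgue measure. We assume no transversality, triangularity, domination, separation, or smallness of the contraction ratios. The pressure formula also holds for Baire generic attractors and repellers, in every dimension and for all $1\le r\le\infty$. Translations alone do not suffice: we construct a smooth, strongly contracting planar system whose dimension drops for all small translations.
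\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The attractor of an iterated function system comes with a natural upper bound for its dimension, and a central problem is to decide how often the bound is attained. For affine maps, Falconer \cite{F88} showed that it is attained for almost all translations if the linear parts have norm less than $\frac13$. Solomyak \cite{So} relaxed $\frac13$ to $\frac12$, and Jordan, Pollicott, and Simon \cite{JPS} treated ergodic measures. These are instances of the transversality method; see also Pollicott and Simon \cite{PS}. Individual self-affine sets satisfying irreducibility and separation conditions were handled by B\'ar\'any, Hochman, and Rapaport \cite{BHR} in the plane and, recently, by Li, Pan, and Zhang \cite{LPZ} in $\R^d$. For generic analytic conformal systems, see K\"aenm\"aki \cite{K}.

For maps which are neither conformal nor affine, the upper bound is the root of the subadditive pressure. It was established in increasing generality by Falconer \cite{F94}, Zhang \cite{Z}, and Feng and Simon \cite{FS1}. Stationary measures of $C^{1+\alpha}$ systems are now known to be exact-dimensional by Brown and Rodriguez Hertz \cite{BRH}, but matching lower bounds have required additional structure. Feng and Simon \cite{FS2} obtained them for almost every parameter under a generalized transversality condition. They verified it, under a norm bound, for translations of conformal systems, of triangular systems with a common strong stable direction, and of their products. B\'ar\'any and K\"aenm\"aki \cite[Theorem 3.1]{BK} treated attractors and quasi-Bernoulli measures of planar triangular $C^2$ systems with a common weak stable direction. They assume transversality for the projections along strong stable leaves, and verify it for translations under sign or size conditions on the second derivatives. Most recently, Li, Pan, Tong, and Xu \cite{LPTX} used additive combinatorics to prove the formula for strongly separated planar systems which are uniformly non-conformal and weakly irreducible. They also proved it, for $r>1$, for $C^r$ generic surface repellers and $C^r$ generic strongly separated planar systems.

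In this paper we show that the formula is typical in every dimension, with overlaps and arbitrary contraction ratios allowed. Our main result, Theorem \ref{thm:main}, gives all the conclusions of \cite[Theorem 3.1]{BK}, for an arbitrary ergodic measure, for almost every smooth perturbation of an arbitrary $C^{1+\alpha}$ system. No transversality is assumed. Its consequences are stated in Section \ref{sec:results}. The perturbations form an infinite-dimensional family, and Theorem \ref{thm:example} shows that they cannot be replaced by translations.

The trouble with a translation is that it moves the strong stable leaves together with the points it is supposed to separate. We perturb instead by bump functions at many scales. For two typical orbits with $n$ common symbols, we find a bump of size $e^{-o(n)}$ which, during the relevant time, is visited once by one orbit and never by the other. It acts like one of the independent errors in the random model of \cite{JPS}, although the system is deterministic. Localized perturbations have been used for related purposes by Moreira and Yoccoz \cite{MY}, Tsujii \cite{T}, and Avila, Crovisier, and Wilkinson \cite{ACW}.

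\subsection{Setting and upper bounds}

Fix $d\ge1$, $N\ge2$, and a compact convex set $Z\subset\R^d$ with non-empty interior. For $1\le r\le\infty$, let $\EE^r=C^r(Z,\R^d)^N$, where a non-integer $r$ refers to the H\"older space. Let $\EE^r_\triangle$ be the closed subspace of tuples whose derivative matrices are everywhere lower triangular. We call $\Phi=(F_i)_{i=1}^N\in\EE^r$ an \emph{iterated function system} (IFS) if $F_i(Z)\subset\inter Z$ and there are $0<\tau<\rho<1$ with
\begin{equation}\label{eq:ifs}
\tau|x-y|\le|F_i(x)-F_i(y)|\le\rho|x-y|
\end{equation}
for all $i$ and all $x,y\in Z$. This is a $C^1$ open condition. The systems of \cite{BK} which map the square into its interior become IFSs in $\EE^2_\triangle$ after the second coordinate is rescaled.

Let $\Sigma=\{1,\dots,N\}^\N$, let $\Sigma_n$ be the set of words of length $n$, and let $\sigma$ be the left shift. We write $\iii|_n=i_1\cdots i_n$ and $F_{\iii|_n}=F_{i_1}\circ\dots\circ F_{i_n}$. The cylinder of a word $w$ is $[w]$, and $|\iii\wedge\jjj|$ is the length of the common prefix of $\iii$ and $\jjj$. The \emph{canonical projection} is $\pi(\iii)=\lim_nF_{\iii|_n}(x)$ and the \emph{attractor} is $X=\pi(\Sigma)$. Balls are closed and $\LL^d$ is Lebesgue measure.

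For a matrix $A$ with singular values $\alpha_1\ge\dots\ge\alpha_d$, put $\varphi^s(A)=\alpha_1\cdots\alpha_k\alpha_{k+1}^{s-k}$ if $0\le s<d$ and $k=\lfloor s\rfloor$, and $\varphi^s(A)=|\det A|^{s/d}$ if $s\ge d$. The \emph{subadditive pressure} is
\[
P(s)=\lim_{n\to\infty}\frac1n\log\sum_{w\in\Sigma_n}\max_{x\in X}\varphi^s(D_xF_w),
\]
and $s_0=s_0(\Phi)>0$ is its unique root. The limit is an infimum, so $s_0$ is upper semicontinuous in the $C^1$ topology.

Let $\mu$ be an ergodic $\sigma$-invariant probability measure with entropy $h(\mu)$. Its \emph{Lyapunov exponents} $0<\chi_1\le\dots\le\chi_d$ and the numbers $\chi^s=\chi^s(\mu,\Phi)$ are the almost sure limits
\[
\chi_k=-\lim_{n\to\infty}\tfrac1n\log\alpha_k(D_{\pi(\sigma^n\iii)}F_{\iii|_n}),\qquad
\chi^s=-\lim_{n\to\infty}\tfrac1n\log\varphi^s(D_{\pi(\sigma^n\iii)}F_{\iii|_n}).
\]
The \emph{Lyapunov dimension} is $\diml(\mu,\Phi)=\max\{s\in[0,d]:\chi^s\le h(\mu)\}$. By Feng and Simon \cite[Theorems 1.1 and 1.2]{FS1}, the upper Minkowski and upper packing dimensions satisfy
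\begin{equation}\label{eq:upper}
\udimm(X)\le\min\{d,s_0\},\qquad\udimp(\pi_*\mu)\le\diml(\mu,\Phi)
\end{equation}
for every $C^1$ IFS. By the subadditive variational principle (see \cite{CFH} and \cite[Section 2]{FS2}), there is an ergodic $\mu$ with
\begin{equation}\label{eq:vp}
h(\mu)=\chi^{s_0}(\mu,\Phi)>0.
\end{equation}

\subsection{Typical systems and a concrete example}\label{sec:results}

We are interested in the following two properties.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The measure $\pi_*\mu$ is exact-dimensional with $\dim(\pi_*\mu)=\diml(\mu,\Phi)$, and $\pi_*\mu\ll\LL^d$ if $h(\mu)>\chi_1+\dots+\chi_d$.
\item\label{D2} We have $\dimh(X)=\udimm(X)=\min\{d,s_0\}$, and $\LL^d(X)>0$ if $s_0>d$.
\end{enumerate}
Following Hunt, Sauer, and Yorke \cite{HSY}, a subset of a complete metric vector space is \emph{shy} if it lies in a Borel set all of whose translates are null for one compactly supported probability measure. A property holds for a \emph{prevalent} IFS if the IFSs without it form a shy set.

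\begin{theorem}\label{thm:typical}
Let $\EE$ be either $\EE^r$ or $\EE^r_\triangle$.
\begin{enumerate}
\item If $1<r\le\infty$ and $\mu$ is ergodic, then a prevalent IFS in $\EE$ satisfies \ref{D1} and \ref{D2}.
\item If $1\le r\le\infty$, then $\dimh(X)=\udimm(X)=\min\{d,s_0\}$ for a residual set of IFSs in $\EE$.
\end{enumerate}
\end{theorem}

We do not know whether (1) holds for $r=1$. For parametrized families, one fixed and arbitrarily small perturbation replaces every transversality hypothesis.

\begin{corollary}\label{cor:family}
Let $r>1$, let $\EE$ be either $\EE^r$ or $\EE^r_\triangle$, and let $\mu$ be ergodic. Let $(\Phi_u)_{u\in U}$, with $U\subset\R^k$ open, be a family in $\EE$ which is Borel measurable in the $C^1$ topology. Then there are arbitrarily $C^\infty$ small $\Psi\in\EE$ such that $\Phi_u+\Psi$ satisfies \ref{D1} and \ref{D2} for $\LL^k$-almost every $u$ for which it is an IFS.
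\end{corollary}

Next, let $f$ be a $C^r$ self-map of a $d$-dimensional Riemannian manifold. A non-empty compact set $\Lambda=f(\Lambda)$ is a \emph{repeller} if $\|(D_xf)^{-1}\|<1$ on $\Lambda$ and $\Lambda=\bigcap_{n\ge0}f^{-n}(U)$ for some open $U\supset\Lambda$. If $U$ is small, then every $g$ in a $C^1$ neighbourhood $\mathcal V$ of $f$ has the repeller $\Lambda_g=\bigcap_{n\ge0}g^{-n}(U)$, and $g|_{\Lambda_g}$ is conjugate to $f|_\Lambda$ by a homeomorphism depending continuously on $g$; see \cite{PU}. Let $s_0(g)$ be the root of the subadditive pressure of the potentials $\log\varphi^s((D_xg^n)^{-1})$ on $\Lambda_g$. The case $d=2$, $r>1$ of the next theorem is due to Li, Pan, Tong, and Xu \cite{LPTX}.

\begin{theorem}\label{thm:repeller}
For all $d\ge1$ and $1\le r\le\infty$, we have $\dimh(\Lambda_g)=\udimm(\Lambda_g)=s_0(g)$ for a $C^r$ residual set of $C^r$ maps $g\in\mathcal V$.
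\end{theorem}

Falconer's theorem suggests that, for strong contractions, almost every translation of \emph{every} smooth system should satisfy \ref{D2}. This is false, already in the class studied in \cite{BK}.

\begin{theorem}\label{thm:example}
For every $0<\lambda\le\frac1{10}$ there is a $C^\infty$ IFS $F_i(x,y)=(f_i(x),g_i(x,y))$, $i\in\{1,2\}$, on a unit square, with disjoint images and with
\[
f_i'=\lambda^2,\qquad\lambda/2\le(g_i)'_y\le2\lambda,\qquad\|DF_i\|\le3\lambda,
\]
such that for all $\ttt=(t_1,t_2)$ in a neighbourhood of the origin of $\R^4$ the attractor $X_\ttt$ of $(F_1+t_1,F_2+t_2)$ satisfies
\[
\udimm(X_\ttt)\le\frac{\log992}{10\log(1/\lambda)}<\frac{\log2}{\log(1/\lambda)}=s_0(\ttt).
\]
\end{theorem}

Thus one cannot take $\Psi=0$ in Corollary \ref{cor:family}. The example also shows that the conditions on second derivatives in \cite[Theorems 1.1 and 1.2]{BK} cannot be dropped, and that a translational family with arbitrarily small norms can fail the generalized transversality condition of \cite{FS2}.

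\section{Estimates in Lyapunov charts}

In this section $\Phi$ is a fixed IFS of class $C^{1+\alpha}$, $0<\alpha<1$, and $\mu$ is ergodic. Let $\theta_1>\dots>\theta_q$ be the distinct values of $e^{-\chi_k}$. Split $\R^d=E_1\oplus\dots\oplus E_q$ into coordinate subspaces whose dimensions are the multiplicities. Put $V_l=E_1\oplus\dots\oplus E_l$ and $d_l=\dim V_l$, and let $\Pi_l$ be the orthogonal projection onto $V_l$. The function $s\mapsto\chi^s$ is affine between consecutive members of $0,d_1,\dots,d_q$. Write $v_l$ for the $E_l$-component of $v$, and $\|v\|_*=\max_l|v_l|$. We call a matrix $B$ \emph{$\eps$-diagonal} if
\[
\bigl||(Bv)_l|-\theta_l|v_l|\bigr|\le\eps\|v\|_*\qquad\text{for all $v$ and $l$.}
\]

Let $\hat\mu$ be the invariant extension of $\mu$ to two-sided sequences, on which we put $\pi(\iii)=\pi(i_1i_2\cdots)$. The Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KM} gives, for every $\eps>0$, measurable invertible matrices $\Gamma(\iii)$ such that, $\hat\mu$-almost surely,
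\begin{equation}\label{eq:chart}
\Gamma(\iii)\,D_{\pi(\sigma\iii)}F_{i_1}\,\Gamma(\sigma\iii)^{-1}\text{ is $\tfrac\eps2$-diagonal},\qquad\log\|\Gamma(\sigma^n\iii)^{\pm1}\|=o(|n|).
\end{equation}
The \emph{secant matrix} of a map $F$ at $x,y$ is the mean of $DF$ over the segment $[x,y]$. It sends $x-y$ to $F(x)-F(y)$.

\begin{lemma}\label{lem:linear}
There is $c\ge1$, depending only on the exponents, such that the following holds for all small $\eps>0$. If $B_1,\dots,B_n$ are $\eps$-diagonal and $B^{(k)}=B_k\cdots B_1$, then
\begin{enumerate}
\item $\|B^{(k)}v\|_*\le e^{c\eps k}\|v\|_*^{1-k/n}\|B^{(n)}v\|_*^{k/n}$ for $1\le k\le n$ and $v\ne0$,
\item $|\det(\Pi_lB^{(n)}|_{V_l})|\ge e^{-n(\chi^{d_l}+c\eps)}$ for $1\le l\le q$,
\item $\varphi^s(B^{(n)})\ge e^{-n(\chi^s+c\eps)}$ for $0\le s\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $2\eps$ is less than $\theta_q$ and all the gaps $\theta_l-\theta_{l+1}$. Then an $\eps$-diagonal matrix is invertible and preserves each cone $\mathcal C_l=\{v:\|\Pi_lv\|_*=\|v\|_*\}$. Hence the least index $l(k)$ with $B^{(k)}v\in\mathcal C_{l(k)}$ is non-increasing in $k$. The norm of $B^{(k)}v$ is attained in the component $l(k)$, so the ratios $\gamma_k=\|B^{(k+1)}v\|_*/\|B^{(k)}v\|_*$ satisfy
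\[
\theta_{l(k)}-\eps\le\gamma_k\le\theta_{l(k+1)}+\eps.
\]
For $k<k'$ we get $\gamma_k\le\gamma_{k'}+2\eps$, and so $\log\gamma_k\le\log\gamma_{k'}+4\eps/\theta_q$. The mean of the first $k$ logarithms therefore exceeds the mean of all $n$ by at most $4\eps/\theta_q$. This is (1).

The space $B^{(k)}V_l\subset\mathcal C_l$ is the graph of a linear map $S_k\colon V_l\to V_l^\perp$ of $\|\cdot\|_*$-norm at most one, and
\[
\Pi_lB^{(k+1)}|_{V_l}=\bigl(\Pi_lB_{k+1}(I+S_k)\bigr)\,\Pi_lB^{(k)}|_{V_l}.
\]
The off-diagonal blocks of $B_{k+1}$ have norm at most $\eps$, and the singular values of its $j$th diagonal block are within $\eps$ of $\theta_j$. So the first factor has determinant of modulus at least $e^{-\chi^{d_l}-c\eps}$, which gives (2). Now (3) follows for $s=d_l$, and then for all $s$ by the concavity of $s\mapsto\log\varphi^s(B^{(n)})$ on $[0,d]$.
\end{proof}

The next lemma replaces the study of strong stable foliations.

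\begin{lemma}\label{lem:volume}
Let $0<s\le d$ and $\beta>\chi^s$. For $\mu$-almost every $\iii$ there is $M$ such that
\begin{equation}\label{eq:volume}
\LL^d(\{x\in Z:|F_{\iii|_n}(x)-\pi(\iii)|\le R\})\le Me^{\beta n}R^s\qquad\text{for all $n\ge0$ and $R>0$.}
\end{equation}
\end{lemma}

\begin{proof}
The bound with $s=\beta=0$ is trivial. By taking geometric means, it is therefore enough to treat $s=d_l$. The set in question lies in $Z$ and has diameter at most $2\tau^{-n}R$, so we may assume that $n$ is large.

Fix a small $\eps$ and an $\iii$ whose whole orbit satisfies \eqref{eq:chart}. Put $p=n-\lceil\eps n\rceil$ and $U_k=Z\cap B(\pi(\sigma^k\iii),\rho^{n-p}\diam Z)$. These sets are convex and $F_{i_k}(U_k)\subset U_{k-1}$. On $U_k$ the derivative of $F_{i_k}$ varies by $O(\rho^{\alpha\eps n})$, whereas $\max_{0\le k\le n}\|\Gamma(\sigma^k\iii)^{\pm1}\|=e^{o(n)}$. Thus, for large $n$ and $1\le k\le p$, all derivative and secant matrices of $\Gamma(\sigma^{k-1}\iii)F_{i_k}\Gamma(\sigma^k\iii)^{-1}$ on $\Gamma(\sigma^k\iii)U_k$ are $\eps$-diagonal.

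Let $G=\Gamma(\iii)F_{\iii|_p}\Gamma(\sigma^p\iii)^{-1}$, and slice $\Gamma(\sigma^p\iii)U_p$ by the translates of $V_l$. By Lemma \ref{lem:linear}(2) for secant matrices, $\Pi_lG$ is injective on each slice. By the same estimate for derivatives, its Jacobian there is at least $e^{-p(\chi^s+c\eps)}$. Changing variables on each slice, integrating over the slices, and undoing the charts, we obtain
\[
\LL^d(\{x\in U_p:|F_{\iii|_p}(x)-\pi(\iii)|\le R\})\le e^{o(n)}e^{p(\chi^s+c\eps)}R^s
\]
uniformly in $R$. Finally, $F_{i_{p+1}\cdots i_n}$ maps $Z$ injectively into $U_p$ with Jacobian at least $\tau^{d(\eps n+1)}$. The claim follows if $\chi^s+c\eps+d\eps\log(1/\tau)<\beta$.
\end{proof}

We also need a version of Katok's horseshoe construction; compare \cite{KM,CPZ,ACW}. We give the proof because we require the inequality \eqref{eq:convex} and its stability.

\begin{lemma}\label{lem:horseshoe}
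Let $0<\eps<h(\mu)$. For infinitely many $n$ there are $W\subset\Sigma_n$ with $\#W\ge e^{n(h(\mu)-\eps)}$, a constant $C_0\ge1$, and a $C^1$ neighbourhood $\UU$ of $\Phi$ with the following property. If $(G_i)\in\UU$ and $Y$ is the attractor of $(G_w)_{w\in W}$, then
\begin{align}
\varphi^s(D_xG_u)&\ge C_0^{-1}e^{-nk(\chi^s(\mu,\Phi)+\eps)},\label{eq:sing}\\
|G_u(x)-G_u(y)|&\le C_0e^{\eps nk}|G_{vu}(x)-G_{vu}(y)|^{k/l}\label{eq:convex}
\end{align}
for all $x,y\in Y$, $0\le s\le d$, $1\le k\le l$, $u\in W^k$, and $v\in W^{l-k}$. Moreover, all $w\in W$ begin with the same symbol $e$ and satisfy $\mu([we])>0$.
\end{lemma}

\begin{proof}
Take the charts \eqref{eq:chart} for a small $\eps'\le\eps/c$. There are a set $\Omega$ of positive $\hat\mu$-measure, a symbol $e$, and a constant $M$ such that each $\iii\in\Omega$ satisfies \eqref{eq:chart} along its orbit, $i_1=e$, and
\[
\|\Gamma(\sigma^{-k}\iii)^{\pm1}\|\le M\rho^{-\alpha k/2}\quad(k\ge0),\qquad0<\mu([\iii|_n])\le e^{-n(h(\mu)-\eps/2)}\quad(n\ge M).
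\]
Let $\delta>0$ be small. After shrinking $\Omega$, we may assume that $\pi$ and $\Gamma$ vary by at most $\delta/2$ on it. Let $x_*$ and $\Gamma_*$ be their values at one point of $\Omega$, and put $B=B(x_*,\delta)\subset Z$. By the ergodic theorem, $\hat\mu(\Omega\cap\sigma^{-n}\Omega)\ge\hat\mu(\Omega)^2/2$ for infinitely many $n$. For such an $n$, large enough, the set $W=\{\iii|_n:\iii\in\Omega\cap\sigma^{-n}\Omega\}$ has the required cardinality and satisfies the last claim.

For $w\in W$ choose a corresponding $\iii$. Put $\Gamma_k=\Gamma(\sigma^{n-k}\iii)$ for $0<k<n$, $\Gamma_0=\Gamma_n=\Gamma_*$, and $U_k=Z\cap B(\pi(\sigma^{n-k}\iii),3\delta\rho^k)$. For $0\le k<n$ and $x\in U_k$, the matrix $\Gamma_{k+1}D_xF_{i_{n-k}}\Gamma_k^{-1}$ differs from the matrix in \eqref{eq:chart} at $\sigma^{n-k-1}\iii$ by $O(M^2\delta^\alpha+M\delta)$. The first term comes from the H\"older continuity and the second from the two end charts. This bound does not depend on $n$, so we may assume that it is less than $\eps'/(4\sqrt d)$.

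Now $n$ and $W$ are fixed. If $(G_i)$ is sufficiently $C^1$ close to $\Phi$, then $G_{i_{n-k+1}\cdots i_n}(B)\subset U_k$ for $0\le k\le n$, and the derivative and secant matrices of $\Gamma_{k+1}G_{i_{n-k}}\Gamma_k^{-1}$ on $\Gamma_kU_k$ are $\eps'$-diagonal. We may assume $\rho^n\le\frac16$, so $G_w(B)\subset B$ and $Y\subset B$. Thus, in the chart $\Gamma_*$, derivatives and differences evolve along every concatenation of words of $W$ by products of $\eps'$-diagonal matrices. Parts (3) and (1) of Lemma \ref{lem:linear} give \eqref{eq:sing} and \eqref{eq:convex}.
\end{proof}

For $W\subset\Sigma_n$, let $\xi_W$ be the uniform Bernoulli measure on $W^\N\subset\Sigma$, and put $\mu_W=\frac1n\sum_{k=0}^{n-1}\sigma^k_*\xi_W$. This measure is ergodic, its entropy is $\frac1n\log\#W$, and $\xi_W\ll\mu_W$. In the situation of Lemma \ref{lem:horseshoe}, we therefore have
\begin{equation}\label{eq:approx}
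h(\mu_W)\ge h(\mu)-\eps,\qquad\chi^s(\mu_W,\Phi')\le\chi^s(\mu,\Phi)+\eps
\end{equation}
for all $\Phi'\in\UU$ and $0\le s\le d$.

\section{Main theorem}

We now define the random perturbation. Let $\MM$ be a countable family of ergodic measures of positive entropy which contains all $\mu_W$ with $\#W\ge2$. The scales of the perturbation depend on the length of the longest repetition,
\[
\ell_n(\iii)=\max_{0\le k<l\le n}|\sigma^k\iii\wedge\sigma^l\iii|.
\]
The following fact is standard; compare Ornstein and Weiss \cite{OW}.

\begin{lemma}\label{lem:repeat}
If $\mu$ is ergodic and $h(\mu)>0$, then $\ell_n(\iii)=o(n)$ for $\mu$-almost every $\iii$.
\end{lemma}

\begin{proof}
Fix $0<\eps<1$ and put $p=\lceil\eps n\rceil$. By the Shannon--McMillan--Breiman theorem, almost surely for all large $n$ we have $\mu([\iii|_{l+p}])\le e^{-ph(\mu)/2}\mu([\iii|_l])$ for all $l\le n$. If $k<l$ and $|\sigma^k\iii\wedge\sigma^l\iii|\ge p$, then $\iii|_l$ and $k$ determine $\iii|_{l+p}$. So the set where both inequalities hold for some $k<l\le n$ has measure at most $n^2e^{-ph(\mu)/2}$. The Borel--Cantelli lemma finishes the proof.
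\end{proof}

The functions $Y_n=\sup_{k\ge n}(\ell_k+\log k)/k$ thus decrease to zero almost surely with respect to a convex combination $\bar\mu$ of all members of $\MM$ with positive weights. Choose $n_1<n_2<\cdots$ with $\bar\mu(Y_{n_j}>1/j)<2^{-j}$. Put $b_n=1/j$ for $n_j\le n<n_{j+1}$, and $b_n=1$ for $n<n_1$. Then $1/n\le b_n\to0$, and almost surely $Y_n\le b_n$ for large $n$. Define
\[
\delta_n=\exp(-nb_n^{1/2}),\qquad a_n=\exp(-nb_n^{1/4}).
\]
Then $\delta_n\to0$ and
\begin{equation}\label{eq:scales}
\log\delta_n=o(n),\qquad\log a_n=o(n),\qquad\sum_na_n\delta_n^{-k}<\infty\quad\text{for all }k.
\end{equation}
Moreover, for all $\mu\in\MM$, all $K\in\N$, and $\mu$-almost every $\iii$,
\begin{equation}\label{eq:short}
\ell_{Kn}(\iii)+\log(Kn)=o(\log(1/\delta_n)).
\end{equation}

We treat both spaces at once. Put $m=d$ if $\EE=\EE^r$ and $m=1$ if $\EE=\EE^r_\triangle$. Let $\bar x$ denote the first $m$ coordinates of $x\in\R^d$, and use the notation $\bar Z$ and $\bar\pi$ accordingly. For an IFS in $\EE$ we have $\overline{F_i(x)}=f_i(\bar x)$, where the maps $f_i\colon\bar Z\to\bar Z$ also satisfy \eqref{eq:ifs}. In the triangular case this holds because $f_i'$ is an eigenvalue of $DF_i$.

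Fix a smooth $\eta\colon\R^m\to[0,1]$ which equals $1$ on $B(0,1)$ and vanishes outside $B(0,2)$. Let $Z_n$ be a maximal $\delta_n$-separated subset of $\bar Z$, so that $\#Z_n=O(\delta_n^{-m})$. A \emph{site} is a triple $\kappa=(i,n,z)$ with $1\le i\le N$, $n\ge1$, and $z\in Z_n$. Let $T$ be the product over all sites of the cubes $[-a_n,a_n]^d$, and let $\PP$ be the product of the normalized Lebesgue measures. For $\ttt=(t_\kappa)\in T$ define $\Psi_\ttt=(\psi_i^\ttt)_{i=1}^N$ by
\[
\psi_i^\ttt(x)=\sum_{n\ge1}\sum_{z\in Z_n}t_{(i,n,z)}\,\eta\Bigl(\frac{\bar x-z}{\delta_n}\Bigr).
\]
By \eqref{eq:scales}, the series and all its derivatives converge uniformly in $(\ttt,x)\in T\times\R^d$. So $\ttt\mapsto\Psi_\ttt$ is a continuous map from the compact space $T$ into $\EE$, and $\Psi_\ttt$ lies in any given $C^\infty$ neighbourhood of zero with positive probability. The construction does not depend on the system to be perturbed.

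\begin{theorem}\label{thm:main}
Let $r>1$ and $\Phi\in\EE$. For $\PP$-almost every $\ttt$ for which $\Phi^\ttt=\Phi+\Psi_\ttt$ is an IFS, it satisfies \ref{D1} for all $\mu\in\MM$, and it satisfies \ref{D2}.
\end{theorem}

\subsection{Components of the proof}

Fix $\Phi\in\EE$, with $r>1$, and rational numbers $0<\tau<\rho<1$. Let $T_0$ be the set of $\ttt$ for which $\Phi^\ttt$ is an IFS with these constants. We write $F_i^\ttt$, $f_i^\ttt$, and $\pi_\ttt$ for the associated objects. Fix an integer $K\ge2$ with $4\rho^K\le\tau(1-\rho)^2$, so that
\begin{equation}\label{eq:K}
\frac{2\rho^K}{1-\rho}\le\frac{1-\rho}2,\qquad\frac{2\rho^{Kn}}{1-\rho}\le\frac{\tau^n}2\quad(n\ge1).
\end{equation}
Our arguments rest on three propositions, which are proved in Section \ref{sec:props}. The first says that typical orbits do not return too close to themselves.

\begin{proposition}\label{prop:separation}
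Let $\mu\in\MM$. For $\PP\times\mu$-almost every $(\ttt,\iii)\in T_0\times\Sigma$ there is $M$ such that
\begin{equation}\label{eq:separation}
|\bar\pi_\ttt(\sigma^k\iii)-\bar\pi_\ttt(\sigma^l\iii)|>8\delta_n\qquad\text{for all $n\ge M$ and $0\le k<l\le Kn$.}
\end{equation}
\end{proposition}

Given $0<s\le d$, $\beta>0$, and $M\in\N$, call $(\ttt,\iii)\in T_0\times\Sigma$ \emph{regular} if \eqref{eq:separation} holds and \eqref{eq:volume} holds for $\Phi^\ttt$, both with this $M$. This is a Borel condition. The second proposition plays the role of transversality.

\begin{proposition}\label{prop:pair}
If $M$ is large enough, then there are numbers $D_p=e^{o(p)}$ such that
\[
\PP(\{\ttt:\text{$(\ttt,\iii)$ and $(\ttt,\jjj)$ are regular and }|\pi_\ttt(\iii)-\pi_\ttt(\jjj)|\le R\})\le D_pe^{\beta p}R^s
\]
for all $R>0$ and all $\iii\ne\jjj$, where $p=|\iii\wedge\jjj|$.
\end{proposition}

The third proposition is needed only for the residual statements. It bounds the dimension by the entropy at a single scale, in the spirit of the semicontinuity results of Hochman and Shmerkin \cite{HS} and Feng \cite{Fe}. Let $\QQ_R$ be the grid of half-open cubes of side $R$, and let $H$ denote Shannon entropy.

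\begin{proposition}\label{prop:onescale}
Let $(G_i)$ be an IFS satisfying \eqref{eq:ifs}, and suppose that $W\subset\Sigma_n$ and $Y=\pi(W^\N)$ satisfy \eqref{eq:convex}. Put $C_1=1+d\log(2+\diam Z)$. Then, for every integer $L\ge2$,
\[
\dimh(Y)\ge\frac{H(\pi_*\xi_W,\QQ_{\rho^{nL}})-Ld\log3-\log\#W-C_1}{nL(\log(1/\rho)+\eps)+\log C_0}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\mu\in\MM$ and rational numbers $0<s\le d$ and $0<\beta<\beta'<h(\mu)$. Let $T_1=\{\ttt\in T_0:\chi^s(\mu,\Phi^\ttt)<\beta\}$. Let $A_{\ttt,M}$ be the set of $\iii$ such that $(\ttt,\iii)$ is regular and $\mu([\iii|_p])\le Me^{-\beta'p}$ for all $p$. By Lemma \ref{lem:volume}, Proposition \ref{prop:separation}, and the Shannon--McMillan--Breiman theorem, for almost every $\ttt\in T_1$ these sets increase to a set of full $\mu$-measure as $M\to\infty$.

Fix a large $M$ and put $\nu_\ttt=(\pi_\ttt)_*(\mu|_{A_{\ttt,M}})$. As $\mu$ has no atoms, we can split the pairs $(\iii,\jjj)$ according to $p=|\iii\wedge\jjj|$. Fubini's theorem and Proposition \ref{prop:pair} give
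\[
\int_{T_1}\int\nu_\ttt(B(x,R))\dd\nu_\ttt(x)\dd\PP(\ttt)\le R^s\sum_{p\ge0}D_pe^{\beta p}Me^{-\beta'p}=CR^s
\]
for all $R>0$, with $C<\infty$. So for almost every $\ttt\in T_1$ the measure $\nu_\ttt$ has finite $s'$-energy for every $s'<s$. If $s=d$, then Fatou's lemma gives $\liminf_{R\to0}R^{-d}\nu_\ttt(B(x,R))<\infty$ for $\nu_\ttt$-almost every $x$, and hence $\nu_\ttt\ll\LL^d$ by \cite[Theorem 2.12]{M}. Letting $M\to\infty$, we conclude that for almost every $\ttt\in T_1$ the lower Hausdorff dimension $\ldimh((\pi_\ttt)_*\mu)$ is at least $s$, and that $(\pi_\ttt)_*\mu\ll\LL^d$ if $s=d$. There are countably many choices of $\mu,\tau,\rho,s,\beta$. Together with \eqref{eq:upper}, this proves \ref{D1}.

It remains to observe that every $C^{1+\alpha}$ IFS which satisfies \ref{D1} for all $\mu_W$ satisfies \ref{D2}. Let $s\le d$ and $s<s_0$, and take $\mu$ as in \eqref{eq:vp}. Then $h(\mu)>\chi^s(\mu)$, so \eqref{eq:approx} gives $W$ with $h(\mu_W)>\chi^s(\mu_W)$. By \ref{D1}, $\dimh(X)\ge s$, and $\LL^d(X)>0$ if $s=d$. The upper bound is \eqref{eq:upper}.
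\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}(1) and Corollary \ref{cor:family}]
If $h(\mu)=0$, then \ref{D1} follows from \eqref{eq:upper}. Otherwise include $\mu$ in $\MM$. Let $S$ be the set of IFSs in $\EE$ which fail \ref{D1} for some member of $\MM$. We have just seen that $S$ contains all those which fail \ref{D2}. It is Borel in the $C^1$ topology: the projected measures depend continuously on the IFS, $\chi^s$ is semicontinuous, and the lower Hausdorff dimension and absolute continuity of a measure are Borel. By Theorem \ref{thm:main}, the law of $\Psi_\ttt$ vanishes on every translate of $S$, so $S$ is shy. By Fubini's theorem, for $\PP$-almost every $\ttt$ we have $\Phi_u+\Psi_\ttt\notin S$ for almost every $u$. This gives the corollary.
\end{proof}

To pass to Baire category, we show that the lower bound is stable.

\begin{lemma}\label{lem:stable}
Let $\Phi\in\EE$ be an IFS of class $C^{1+\alpha}$ and let $0<s<\min\{d,s_0(\Phi)\}$. There are arbitrarily $C^\infty$ small $\Psi_\ttt$ such that every IFS in some $C^1$ neighbourhood of $\Phi+\Psi_\ttt$ has an attractor of Hausdorff dimension greater than $s$.
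\end{lemma}

\begin{proof}
Choose $s<s_1<\min\{d,s_0\}$, take $\mu$ as in \eqref{eq:vp}, and let $\rho<1$ be a contraction constant valid near $\Phi$. Apply Lemma \ref{lem:horseshoe} with $\eps$ so small and $n$ so large that
\[
h(\mu)-\eps>\chi^{s_1}(\mu,\Phi)+\eps,\qquad\frac{s_1\log(1/\rho)-(d\log3)/n}{\log(1/\rho)+\eps}>s.
\]
By \eqref{eq:approx} and Theorem \ref{thm:main}, there are arbitrarily small $\Psi_\ttt$ with $\Phi^\ttt\in\inter\UU$ and $\ldimh((\pi_\ttt)_*\xi_W)\ge s_1$. It follows that
\[
\liminf_{R\to0}\frac{H((\pi_\ttt)_*\xi_W,\QQ_R)}{\log(1/R)}\ge s_1;
\]
see \cite{FLR}. We can thus fix $L$ such that the bound of Proposition \ref{prop:onescale} for $\Phi^\ttt$ exceeds $s$, even after $d\log3$ is subtracted from the entropy. Every IFS sufficiently $C^1$ close to $\Phi^\ttt$ lies in $\UU$ and has canonical projection uniformly within $\rho^{nL}$ of $\pi_\ttt$. Its entropy at this scale is then smaller by at most $d\log3$, and Proposition \ref{prop:onescale} applies to it.
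\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}(2)]
For $\eps>0$, let $\mathcal O_\eps$ be the interior in $\EE$ of the set of IFSs with $\dimh(X)>\min\{d,s_0\}-\eps$. By Lemma \ref{lem:stable} and the upper semicontinuity of $s_0$, its closure contains every IFS in $\EE$ with H\"older derivatives. If $r>1$, these are all the IFSs. If $r=1$, they are dense, because precomposing with a homothety and mollifying preserve triangularity. So $\bigcap_k\mathcal O_{1/k}$ is residual, and \eqref{eq:upper} finishes the proof.
\end{proof}

\section{Proofs of the propositions}\label{sec:props}

All probabilities will be estimated by varying one coordinate $t_\kappa$ and freezing the others. We refer to the resulting sections of a subset of $T$ as \emph{$\kappa$-sections}. Given $\ttt\in T_0$, we say that $\hhh\in\Sigma$ \emph{visits} the site $\kappa=(i,n,z)$ \emph{at time} $l\ge1$ if
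\[
h_l=i\qquad\text{and}\qquad|\bar\pi_\ttt(\sigma^l\hhh)-z|\le3\delta_n.
\]
Put $\eta_l=\eta((\bar\pi_\ttt(\sigma^l\hhh)-z)/\delta_n)$ if $h_l=i$, and $\eta_l=0$ otherwise. Thus $\eta_l=0$ unless there is a visit at time $l$.

Suppose that $\ttt'\in T_0$ differs from $\ttt$ only at $\kappa$, and write $v=t'_\kappa-t_\kappa$ and $e_k=\pi_{\ttt'}(\sigma^k\hhh)-\pi_\ttt(\sigma^k\hhh)$. Then
\[
e_k-\eta_{k+1}v=F^{\ttt'}_{h_{k+1}}(\pi_{\ttt'}(\sigma^{k+1}\hhh))-F^{\ttt'}_{h_{k+1}}(\pi_\ttt(\sigma^{k+1}\hhh)),
\]
which has norm at most $\rho|e_{k+1}|$. By iteration,
\begin{equation}\label{eq:compare}
|e_k-\eta_{k+1}v|\le|v|\sum_{l\ge k+2}\rho^{l-k-1}\eta_l,\qquad|e_k|\le\frac{|v|}{1-\rho}.
\end{equation}
The same argument for the maps $f_i$ gives \eqref{eq:compare} with $\bar e_k$ and $\bar v$ in place of $e_k$ and $v$.

\subsection{Separation of orbits}

We begin with an induction on the period, as in the Kupka--Smale theorem.

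\begin{lemma}\label{lem:periodic}
For almost every $\ttt\in T_0$, the map $\bar\pi_\ttt$ is injective on the set of periodic sequences.
\end{lemma}

\begin{proof}
Suppose that it is not. Choose periodic $\iii\ne\jjj$ with $\bar\pi_\ttt(\iii)=\bar\pi_\ttt(\jjj)=x$ whose least periods $p$ and $q$ have the smallest possible sum. The maps $f_i^\ttt$ are injective, so after shifting we may assume that $i_1\ne j_1$.

We claim that $\bar\pi_\ttt(\sigma^k\iii)\ne x$ for $0<k<p$. Otherwise, write $\iii|_p=uw$ with $|u|=k$. Both $f^\ttt_u$ and $f^\ttt_w$ fix $x$, so $u^\infty=w^\infty$ by minimality. Then $\iii=u^\infty$, contradicting the choice of $p$. The same claim holds for $\jjj$ and $q$.

Take $z\in Z_n$ within $\delta_n$ of $\bar\pi_\ttt(\sigma\jjj)$, and put $\kappa=(j_1,n,z)$. The two orbits are finite. So for large $n$, a visit of $\hhh\in\{\iii,\jjj\}$ to $\kappa$ at time $l$ forces $\bar\pi_\ttt(\sigma^l\hhh)=\bar\pi_\ttt(\sigma\jjj)$, and hence $\bar\pi_\ttt(\sigma^{l-1}\hhh)=x$. By the claim and $i_1\ne j_1$, the sequence $\iii$ never visits $\kappa$, and $\jjj$ does not visit it at the times $2,\dots,q$.

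The exceptional parameters are thus covered by countably many Borel sets, indexed by $(\iii,\jjj,\kappa)$, on which this configuration occurs. Let $\ttt$ and $\ttt'$ lie in the same $\kappa$-section of one of them. By \eqref{eq:compare}, $\bar\pi_{\ttt'}(\jjj)=\bar\pi_{\ttt'}(\iii)=x$, so $f^{\ttt'}_{\jjj|_q}$ fixes $x$. But $f^{\ttt'}_{\jjj|_q}(x)=x+\bar v$, so $\bar v=0$. Every $\kappa$-section is therefore null, and Fubini's theorem applies.
\end{proof}

For $\gamma>0$, let $T(\gamma)$ be the set of $\ttt\in T_0$ for which distinct sequences of period at most $K$ have $\bar\pi_\ttt$-images at distance at least $\gamma$. By Lemma \ref{lem:periodic}, these sets exhaust $T_0$ up to a null set as $\gamma\to0$. On each of them the classical transversality estimate holds, however close $\rho$ is to one.

\begin{lemma}\label{lem:trans}
For every $\gamma>0$ there is $C$ such that
\[
\PP(\{\ttt\in T(\gamma):|\bar\pi_\ttt(\iii)-\bar\pi_\ttt(\jjj)|\le R\})\le CR^m
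\]
for all $R>0$ and all $\iii,\jjj\in\Sigma$ with $i_1\ne j_1$.
\end{lemma}

\begin{proof}
Fix $n$ with $30\delta_n<(1-\rho)\gamma$. We may assume that $R\le\delta_n$. Let $\ttt$ belong to the event, and put $B=B(\bar\pi_\ttt(\iii),5\delta_n)$. Call $\hhh$ \emph{returning} if $\bar\pi_\ttt(\hhh)\in B$ and $\bar\pi_\ttt(\sigma^k\hhh)\in B$ for some $1\le k\le K$. In that case $f^\ttt_{\hhh|_k}$ maps a point of $B$ into $B$, so its fixed point is within $15\delta_n/(1-\rho)$ of the centre of $B$. By the definition of $T(\gamma)$, the sequence $(\hhh|_k)^\infty$ is the same for all returning $\hhh$. In particular, all returning sequences have the same first symbol.

So one of $\iii,\jjj$ is not returning. Suppose that it is $\jjj$; the other case is symmetric. Take $z\in Z_n$ within $\delta_n$ of $\bar\pi_\ttt(\sigma\jjj)$, and put $\kappa=(j_1,n,z)$. If $\hhh$ visits $\kappa$ at time $l$, then $\bar\pi_\ttt(\sigma^{l-1}\hhh)$ is within $4\delta_n$ of $\bar\pi_\ttt(\jjj)$ and so lies in $B$. Hence $\jjj$ has no visits at the times $2,\dots,K$. The sequence $\iii$ has no visit at time $1$. If it had visits at times $2\le l<l'\le K$, then $\iii$ and $\sigma^{l-1}\iii$ would both be returning, although their first symbols are $i_1$ and $j_1$. So $\iii$ has at most one visit up to time $K$.

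Put $\Delta(\ttt)=\bar\pi_\ttt(\jjj)-\bar\pi_\ttt(\iii)$. If $\ttt'$ belongs to the event and differs from $\ttt$ only at $\kappa$, then \eqref{eq:compare} and \eqref{eq:K} give
\[
|\Delta(\ttt')-\Delta(\ttt)-\bar v|\le\Bigl(\rho+\frac{2\rho^K}{1-\rho}\Bigr)|\bar v|\le\frac{1+\rho}2|\bar v|.
\]
Thus $|\bar v|\le4R/(1-\rho)$. We have covered the event by at most $2\#Z_n$ Borel sets, indexed by $\kappa$, whose $\kappa$-sections have probability $O((R/a_n)^m)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:separation}]
Fix $\gamma>0$ and an $\iii$ satisfying \eqref{eq:short}. For $k<l$, remove the common prefix of $\sigma^k\iii$ and $\sigma^l\iii$. Its length is at most $\ell_l(\iii)$. By \eqref{eq:ifs} and Lemma \ref{lem:trans}, for $0<\eps<1$,
\[
\PP(\{\ttt\in T(\gamma):|\bar\pi_\ttt(\sigma^k\iii)-\bar\pi_\ttt(\sigma^l\iii)|\le\eps\tau^{\ell_l(\iii)}l^{-3}\})\le C\eps l^{-3}.
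\]
The sum over all $k<l$ is $O(\eps)$. So for almost every $\ttt\in T(\gamma)$ there is $\eps>0$ for which none of these events occurs. The distances in \eqref{eq:separation} are then at least $\eps\tau^{\ell_{Kn}(\iii)}(Kn)^{-3}$, which equals $\delta_n^{o(1)}$ by \eqref{eq:short}. Let $\gamma\to0$ and apply Fubini's theorem.
\end{proof}

\subsection{The estimate for pairs}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
By \eqref{eq:scales}, we may take $M$ so large that
\begin{equation}\label{eq:small}
2\sqrt d\,a_n\le(1-\rho)\delta_n\qquad\text{for all }n\ge M.
\end{equation}
Put $n=\max\{p,M\}$. If $R>\delta_n$, then the probability is at most $\delta_n^{-d}R^s$. Assume that $R\le\delta_n$, and let $\ttt$ belong to the event.

We first find a site which is visited only once. Write $x_l=\bar\pi_\ttt(\sigma^l\iii)$ and $y_l=\bar\pi_\ttt(\sigma^l\jjj)$. Since $|x_0-y_0|\le\delta_n$, there is a largest $k\in\{0,\dots,p\}$ with $|x_k-y_k|\le4\delta_n$. Take $z\in Z_n$ within $\delta_n$ of $y_{k+1}$, and put $\kappa=(j_{k+1},n,z)$.

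If $\hhh$ visits $\kappa$ at time $l$, then applying $f^\ttt_{j_{k+1}}$ gives $|\bar\pi_\ttt(\sigma^{l-1}\hhh)-y_k|\le4\delta_n$. Suppose that $l\le Kn$. For $\hhh=\jjj$, \eqref{eq:separation} forces $l=k+1$. For $\hhh=\iii$ we get $|x_{l-1}-x_k|\le8\delta_n$, so again $l=k+1$. But then $i_{k+1}=j_{k+1}$, which means that $k+1\le p$, and $|x_{k+1}-y_{k+1}|\le4\delta_n$. This contradicts the choice of $k$. Thus, up to time $Kn$, the sequence $\iii$ does not visit $\kappa$, and $\jjj$ visits it only at time $k+1$, with $\eta_{k+1}=1$.

The event is therefore covered by at most $(p+1)\#Z_n$ Borel sets, indexed by $(k,z)$, on which this pattern occurs. Fix $\ttt$ in one of them, and let $\ttt'$ be any other point in the same $\kappa$-section. Put $G=F^\ttt_{\iii|_k}=F^\ttt_{\jjj|_k}$ and $y=\pi_\ttt(\sigma^k\jjj)$. Note that $y+v=F^{\ttt'}_{j_{k+1}}(\pi_\ttt(\sigma^{k+1}\jjj))\in Z$. By \eqref{eq:compare},
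\[
|\pi_{\ttt'}(\iii)-\pi_\ttt(\iii)|\le\frac{\rho^{Kn}}{1-\rho}|v|,\qquad|\pi_{\ttt'}(\sigma^k\jjj)-(y+v)|\le\frac{\rho^{Kn-k}}{1-\rho}|v|.
\]
By \eqref{eq:compare} and \eqref{eq:small}, every orbit point moves by at most $\delta_n$. So the moved orbit of $\jjj$ is still unaffected by the bump at the times $1,\dots,k$, and $\pi_{\ttt'}(\jjj)=G(\pi_{\ttt'}(\sigma^k\jjj))$. The map $G$ is $\rho^k$-Lipschitz and $|\pi_{\ttt'}(\iii)-\pi_{\ttt'}(\jjj)|\le R$. Hence \eqref{eq:K} gives
\[
|G(y+v)-\pi_\ttt(\iii)|\le R+\tfrac12\tau^n|v|.
\]
We also have $|G(y)-\pi_\ttt(\iii)|\le R$ and $|G(y+v)-G(y)|\ge\tau^n|v|$. It follows that $\frac12\tau^n|v|\le2R$, and so
\[
|G(y+v)-\pi_\ttt(\iii)|\le3R.
\]
Here only $v$ depends on $\ttt'$. By \eqref{eq:volume} for $(\ttt,\iii)$, the possible values of $v$ lie in a set of Lebesgue measure at most $Me^{\beta k}(3R)^s$. Fubini's theorem now gives the claim with
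\[
D_p=\delta_n^{-d}+3^dM(p+1)(2a_n)^{-d}\#Z_n,
\]
which is $e^{o(p)}$ by \eqref{eq:scales}.
\end{proof}

\subsection{The bound from a single scale}

\begin{proof}[Proof of Proposition \ref{prop:onescale}]
Write $\omega=w_1w_2\cdots\in W^\N$, and let $S=\sigma^n$. Put $R=\rho^{nL}$ and $H_0=H(\pi_*\xi_W,\QQ_R)$, and let $Q(\omega)\in\QQ_R$ be the cube containing $\pi(\omega)$. For $1\le k<L$ and $u\in W^k$, let $p(\,\cdot\mid u,Q)$ be the conditional law of $w_{k+1}$ given $w_1\cdots w_k=u$ and $Q(\omega)=Q$. If the condition has measure zero, choose this law arbitrarily. Put
\[
I_k(\omega)=-\log p(w_{k+1}\mid w_1\cdots w_k,Q(\omega)).
\]
The word $w_1\cdots w_L$ leaves at most $(2+\diam Z)^d$ possibilities for $Q(\omega)$. By the chain rule for entropy,
\begin{equation}\label{eq:chain}
\sum_{k=1}^{L-1}\int I_k\dd\xi_W\le H(w_1\cdots w_L\mid Q)\le L\log\#W-H_0+C_1-1.
\end{equation}

For $J\in\N$ and $1\le l\le J(L-1)$, write $k(l)=\lceil l/J\rceil$. By Birkhoff's theorem, applied to each $I_k$ on the window $J(k-1)<l\le Jk$, the quantity $J^{-1}\sum_lI_{k(l)}(S^{l-k(l)}\omega)$ converges almost surely to the left-hand side of \eqref{eq:chain}. So there are $J_0$ and a set $E$ of positive measure such that
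\begin{equation}\label{eq:birkhoff}
\sum_{l=1}^{J(L-1)}I_{k(l)}(S^{l-k(l)}\omega)\le J(L\log\#W-H_0+C_1)\qquad(\omega\in E,\ J\ge J_0).
\end{equation}

Let $J\ge J_0$, and let $D$ be a Borel set of diameter at most $R_J=(C_0^{-1}e^{-\eps nL}R)^J$. Given $w_1\cdots w_l$ with $1\le l\le J(L-1)$, let $u$ consist of its last $k=k(l)$ letters. Since $k/l\ge1/J$, \eqref{eq:convex} shows that the set
\[
\{G_u(x):x\in Y\text{ and }G_{w_1\cdots w_l}(x)\in D\}
\]
has diameter at most $R$. It thus meets at most $3^d$ cubes $Q\in\QQ_R$. Summing over these cubes, define
\[
q(w\mid w_1\cdots w_l)=3^{-d}\sum_Qp(w\mid u,Q).
\]
The sum over $w\in W$ is at most one. Hence the products $\prod_{l=1}^{J(L-1)}q(w_{l+1}\mid w_1\cdots w_l)$, summed over all words of $J(L-1)+1$ letters, add up to at most $\#W$.

If $\pi(\omega)\in D$, then $Q(S^{l-k}\omega)$ is one of the cubes in the sum, so that
\[
q(w_{l+1}\mid w_1\cdots w_l)\ge3^{-d}e^{-I_k(S^{l-k}\omega)}.
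\]
By \eqref{eq:birkhoff}, the set $E\cap\pi^{-1}(D)$ therefore meets at most $\#W\exp(J(L\log\#W-H_0+C_1+Ld\log3))$ cylinders of $J(L-1)+1$ letters. Consequently
\[
\xi_W(E\cap\pi^{-1}(D))\le\exp\bigl(-J(H_0-Ld\log3-\log\#W-C_1)\bigr).
\]
The claim follows from the mass distribution principle, applied to $\pi_*(\xi_W|_E)$ along the geometric sequence $(R_J)$.
\end{proof}

\section{Repellers}

We deduce Theorem \ref{thm:repeller} from Lemma \ref{lem:stable} by finding inverse branches which can be perturbed independently. We use the following known facts. First, $\udimm(\Lambda_g)\le s_0(g)$ by \cite[Theorem 1.3]{FS1}. Second, by \cite{CFH} and expansiveness, the pressure is the maximum over invariant measures $\nu$ of
\[
h_\nu(g)+\inf_n\frac1n\int\log\varphi^s((D_xg^n)^{-1})\dd\nu(x),
\]
and the maximum is attained at an ergodic measure. After conjugating to $f|_\Lambda$, this expression is jointly upper semicontinuous in $\nu$ and $g$. So $s_0(g)$ is upper semicontinuous in the $C^1$ topology. Third, $s_0(g)\le d$ by Ruelle's inequality. Finally, $\Lambda_g$ has Markov partitions of arbitrarily small diameter, with finite-to-one coding; see \cite{PU}.

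\begin{proof}[Proof of Theorem \ref{thm:repeller}]
Smooth maps are $C^1$ dense. So, as in the proof of Theorem \ref{thm:typical}(2), it suffices to prove the following. If $g\in\mathcal V$ is $C^r$ with $r>1$ and $0<s<s_0(g)$, then there are maps $g'$ arbitrarily $C^r$ close to $g$ such that $\dimh(\Lambda_{g''})>s$ for all $g''$ sufficiently $C^1$ close to $g'$. Fix $s<s_1<s_0(g)$.

\emph{Step 1: a system of inverse branches.} Take a small $\delta>0$ and a Markov partition $\{R_a\}$ whose diameter is much smaller than $\delta$. Let $B_a\subset U$ be the ball of radius $\delta$ about a point of $R_a$. Using normal coordinates, identify all the $B_a$ with one Euclidean ball $Z$. For each allowed transition $e=(a,a')$, the inverse branch of $g$ taking $R_{a'}$ into $R_a$ is a contraction $F_e\colon B_{a'}\to\inter B_a$. These maps form an IFS on $Z$, with the transitions as symbols.

An ergodic maximizing measure for $s_0(g)$ lifts to an ergodic measure $\mu$ on admissible sequences, and $h(\mu)>\chi^{s_1}(\mu)$. Lemma \ref{lem:horseshoe} gives $\eps$, $n$, and $W$ which satisfy \eqref{eq:sing} and
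\begin{equation}\label{eq:many}
\#W-1>e^{n(\chi^{s_1}(\mu)+\eps)}.
\end{equation}
By the last claim of that lemma, the words of $W$ are admissible loops at one state $a$. So the maps $F_w\colon B_a\to\inter B_a$ are inverse branches of $g^n$, and their attractor $Y$ lies in $\Lambda_g$. They are distinct because the coding is finite-to-one. Distinct inverse branches on a connected set have disjoint images. Thus $g^n|_Y$ is the full shift on $W$.

\emph{Step 2: a first return system.} Remove one word from $W$ to get $W'$, with attractor $Y'$. The set $\Xi=\bigcup_{k=0}^{n-1}g^k(Y')$ is compact and $g$-invariant. The topological entropy of $g^n$ is at most $\log\#W'$ on $\Xi$ and equals $\log\#W$ on $Y$, so $Y\not\subset\Xi$. Fix $b\in W'$. There is then a finite word $v$ over $W$ with $y=\pi(vb^\infty)\notin\Xi$.

Let $(y_k)_{k\in\mathbb Z}$ be the $g$-orbit with $y_{-nj}=F_b^j(y)$ for $j\ge0$. It lies in $\Xi$ for large $k$ and approaches $\Xi$ as $k\to-\infty$. In particular $y$ is not periodic, and $\Xi^*=\Xi\cup\{y_k:k\ne0\}$ is a compact subset of $\Lambda_g$ which does not contain $y$.

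Let $Z'\subset\inter B_a$ be a small coordinate ball centred at $y$, and let $J$ be large. For $u\in(W')^L$, put $G_u=F_{vb^Jub^J}$. These are inverse branches of $g^p$, where $p=n(|v|+2J+L)$ and $|v|$ counts letters of $W$. They map $Z'$ into its interior. For $x\in Z'$, the point $g^k(G_u(x))$ is close to
\begin{itemize}
\item $y_k$, if $0<k<n|v|$,
\item $\Xi$, if $n|v|\le k\le p-nJ$,
\item $y_{k-p}$, if $p-nJ<k<p$.
\end{itemize}
The errors are $O(\rho^{n(J-1)}+\diam Z')$, uniformly in $L$ and $u$. We can therefore fix $Z'$ and $J$ such that
\begin{equation}\label{eq:return}
g^k(G_u(Z'))\subset U\setminus Z'\qquad\text{for }0<k<p,
\end{equation}
for all $L$ and $u$. By \eqref{eq:sing}, the pressure at $s_1$ of the IFS $(G_u)$ on $Z'$ is at least $L\log\#W'-p(\chi^{s_1}(\mu)+\eps)$. By \eqref{eq:many}, we can fix $L$ so that this is positive.

\emph{Step 3: the perturbation.} Lemma \ref{lem:stable} gives arbitrarily $C^\infty$ small maps $\psi_u\colon\R^d\to\R^d$ such that every IFS $C^1$ close to $(G_u+\psi_u)$ has an attractor of dimension greater than $s$. Fix smooth cut-off functions $\zeta_u$, equal to $1$ on $G_u(Z')$, whose supports are disjoint, lie in $\inter Z'$, and are mapped by $g^p$ into $\inter B_a$. In coordinates, put
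\[
\phi=\mathrm{id}+\sum_u\zeta_u\cdot(\psi_u\circ g^p).
\]
This is a diffeomorphism which equals the identity outside $Z'$, and $\phi\circ G_u=G_u+\psi_u$. Both $\phi$ and $\phi^{-1}$ are arbitrarily $C^r$ close to the identity, so $g'=\phi^{-1}\circ g$ is arbitrarily $C^r$ close to $g$.

By \eqref{eq:return}, the maps $G_u+\psi_u$ are inverse branches of the $p$th iterate of $\phi\circ g'\circ\phi^{-1}=g\circ\phi^{-1}$. If $g''$ is $C^1$ close to $g'$, then the $p$th iterate of $\phi\circ g''\circ\phi^{-1}$ has inverse branches on $Z'$ which are $C^1$ close to them. Their attractor has dimension greater than $s$. Its preimage under $\phi$ lies in $\Lambda_{g''}$, since the $g''$-orbits of its points stay in $U$.
\end{proof}

\section{Verifying the example}

The idea is to let the weak contraction ratio depend on several symbols, through the first coordinate. This creates an exact overlap in the second coordinate which no small translation removes.

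\begin{proof}[Proof of Theorem \ref{thm:example}]
On $\Sigma=\{1,2\}^\N$ define
\[
a(\iii)=\begin{cases}1+\lambda^2-\lambda^3,&\text{if }\iii\in[1221],\\1-\lambda+\lambda^2,&\text{if }\iii\in[221],\\1,&\text{otherwise.}\end{cases}
\]
This function depends on four symbols and takes values in $[0.9,1.01]$. Let $f_i(x)=\lambda^2x+i/3$. The intervals $f_w([0,1])$, $w\in\Sigma_4$, are disjoint. So there are smooth functions $b_i\colon\R\to[\lambda/2,2\lambda]$ such that, for every $\jjj\in\Sigma$,
\[
b_i\equiv\lambda\,a(\jjj)/a(i\jjj)\quad\text{on a neighbourhood of }f_{\jjj|_4}([0,1]).
\]
Take a smooth $\zeta\colon\R\to\R$ with $0\le\zeta'\le1$, with $\zeta(y)=y$ near $0$, and with $\|\zeta\|_\infty\|b_i'\|_\infty\le\lambda$ for both $i$. On $Z=[0,1]\times[-\frac12,\frac12]$ put
\[
g_i(x,y)=\lambda y+(b_i(x)-\lambda)\zeta(y).
\]
Then $(g_i)'_y$ is a convex combination of $\lambda$ and $b_i(x)$, and $|(g_i)'_x|\le\lambda$. Also $|g_i(x,y)|\le2\lambda|y|$. So $(F_1,F_2)$ is an IFS with disjoint images and with the stated bounds.

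Let $t_i=(v_i,w_i)$ be small, and write $\pi_\ttt=(\pi^1,\pi^2)$. Then $\pi^1(\jjj)$ stays in the neighbourhood above, and $|\pi^2(\jjj)|\le2\max_i|w_i|$. Hence $g_i(x,y)=\lambda y\,a(\jjj)/a(i\jjj)$ near $\pi_\ttt(\jjj)$. The derivative of the translated map $F_{\iii|_n}$ at $\pi_\ttt(\sigma^n\iii)$ is thus diagonal, with entries $\lambda^{2n}$ and $\lambda^na(\sigma^n\iii)/a(\iii)$. As $2\lambda<1$, we get $s_0(\ttt)=\log2/\log(1/\lambda)$. Furthermore, the function $\Theta=a\pi^2$ satisfies $\Theta(\iii)=a(\iii)w_{i_1}+\lambda\Theta(\sigma\iii)$, so that
\begin{equation}\label{eq:theta}
\Theta(\iii)=\sum_{k\ge0}\lambda^ka(\sigma^k\iii)w_{i_{k+1}}.
\end{equation}

Let $A=12211$ and $B=12121$. For every $\jjj\in\Sigma$,
\begin{align*}
\Theta(A\jjj)&=(1+\lambda^2-\lambda^3)w_1+\lambda(1-\lambda+\lambda^2)w_2+\lambda^2w_2+\lambda^3w_1+\lambda^4\Theta(1\jjj)\\
&=w_1+\lambda w_2+\lambda^2w_1+\lambda^3w_2+\lambda^4\Theta(1\jjj)=\Theta(B\jjj).
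\end{align*}
Moreover, $a(uA\jjj)=a(uB\jjj)$ for every non-empty word $u$. Indeed, if $|u|\ge2$, then the first four symbols agree, and if $|u|=1$, then both values are $1$. By induction on $|u|$,
\begin{equation}\label{eq:overlap}
\pi^2(uA\jjj)=\pi^2(uB\jjj)
\end{equation}
for all non-empty $u$, all $\jjj$, and all small $\ttt$.

Given $\iii$ and $n\ge1$, split the symbols $i_{5n+1},\dots,i_{10n}$ into $n$ blocks of length five, and replace each block $B$ by $A$. By \eqref{eq:overlap} this does not change $\pi^2$, and it changes $\pi^1$ by at most $\lambda^{10n}$. The new sequence lies in one of $32^n31^n=992^n$ cylinders of length $10n$. By \eqref{eq:theta}, each of these has a projection of diameter $O(\lambda^{10n})$. Thus $X_\ttt$ is covered by $992^n$ sets of diameter $O(\lambda^{10n})$, which proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} A. Avila, S. Crovisier, and A. Wilkinson. $C^1$ density of stable ergodicity. \emph{Adv. Math.}, 379, 2021.

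\bibitem{BHR} B. B\'ar\'any, M. Hochman, and A. Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.}, 216, 2019.

\bibitem{BK} B. B\'ar\'any and A. K\"aenm\"aki. Dimension of planar non-conformal attractors with triangular derivative matrices. arXiv:2308.09590, 2023.

\bibitem{BRH} A. Brown and F. Rodriguez Hertz. Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures. arXiv:2611.41798, 2026.

\bibitem{CFH} Y.-L. Cao, D.-J. Feng, and W. Huang. The thermodynamic formalism for sub-additive potentials. \emph{Discrete Contin. Dyn. Syst.}, 20, 2008.

\bibitem{CPZ} Y. Cao, Y. Pesin, and Y. Zhao. Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure. \emph{Geom. Funct. Anal.}, 29, 2019.

\bibitem{F88} K. J. Falconer. The Hausdorff dimension of self-affine fractals. \emph{Math. Proc. Cambridge Philos. Soc.}, 103, 1988.

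\bibitem{F94} K. J. Falconer. Bounded distortion and dimension for non-conformal repellers. \emph{Math. Proc. Cambridge Philos. Soc.}, 115, 1994.

\bibitem{FLR} A.-H. Fan, K.-S. Lau, and H. Rao. Relationships between different dimensions of a measure. \emph{Monatsh. Math.}, 135, 2002.

\bibitem{Fe} D.-J. Feng. Dimension of invariant measures for affine iterated function systems. \emph{Duke Math. J.}, 172, 2023.

\bibitem{FS1} D.-J. Feng and K. Simon. Dimension estimates for $C^1$ iterated function systems and repellers. Part I. \emph{Ergodic Theory Dynam. Systems}, 43, 2023.

\bibitem{FS2} D.-J. Feng and K. Simon. Dimension estimates for $C^1$ iterated function systems and repellers. Part II. \emph{Ergodic Theory Dynam. Systems}, 42, 2022.

\bibitem{HS} M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.}, 175, 2012.

\bibitem{HSY} B. R. Hunt, T. Sauer, and J. A. Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.}, 27, 1992.

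\bibitem{JPS} T. Jordan, M. Pollicott, and K. Simon. Hausdorff dimension for randomly perturbed self affine attractors. \emph{Comm. Math. Phys.}, 270, 2007.

\bibitem{K} A. K\"aenm\"aki. Exponential separation of self-conformal systems. arXiv:2609.23743, 2026.

\bibitem{KM} A. Katok and L. Mendoza. Dynamical systems with nonuniformly hyperbolic behavior. Supplement to A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}. Cambridge University Press, 1995.

\bibitem{LPTX} J. Li, W. Pan, Y. Tong, and D. Xu. Dimensions of surface repellers and attractors of non-linear planar IFSs. arXiv:2608.30744, 2026.

\bibitem{LPZ} J. Li, W. Pan, and Z. Zhang. Dimension of affine iterated function systems on $\R^d$. arXiv:2610.15485, 2026.

\bibitem{M} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz. Stable intersections of regular Cantor sets with large Hausdorff dimensions. \emph{Ann. of Math.}, 154, 2001.

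\bibitem{OW} D. S. Ornstein and B. Weiss. Entropy and data compression schemes. \emph{IEEE Trans. Inform. Theory}, 39, 1993.

\bibitem{PS} M. Pollicott and K. Simon. The Hausdorff dimension of $\lambda$-expansions with deleted digits. \emph{Trans. Amer. Math. Soc.}, 347, 1995.

\bibitem{PU} F. Przytycki and M. Urba\'nski. \emph{Conformal Fractals: Ergodic Theory Methods}. Cambridge University Press, 2010.

\bibitem{So} B. Solomyak. Measure and dimension for some fractal families. \emph{Math. Proc. Cambridge Philos. Soc.}, 124, 1998.

\bibitem{T} M. Tsujii. Fat solenoidal attractors. \emph{Nonlinearity}, 14, 2001.

\bibitem{Z} Y. Zhang. Dynamical upper bounds for Hausdorff dimension of invariant sets. \emph{Ergodic Theory Dynam. Systems}, 17, 1997.

\end{thebibliography}

\end{document}
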